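\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bR}{\mathbb{R}}\newcommand{\bC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathscr{A}}\newcommand{\sC}{\mathscr{C}}\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}\newcommand{\sP}{\mathscr{P}}\newcommand{\sT}{\mathscr{T}}
\newcommand{\sV}{\mathscr{V}}\newcommand{\sX}{\mathscr{X}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bfK}{\mathbf{K}}\newcommand{\bfL}{\mathbf{L}}\newcommand{\bfN}{\mathbf{N}}
\newcommand{\bfO}{\mathbf{O}}\newcommand{\bfT}{\mathbf{T}}\newcommand{\bfE}{\mathbf{E}}
\newcommand{\Db}{\mathrm{D^b}}\newcommand{\hb}{\hom^{\bullet}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
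\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ex}{ex}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},itemsep=0pt}

\begin{document}

\title{Spherical objects on K3~surfaces\\ of arbitrary Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every spherical object on a complex projective K3~surface is stable for some Bridgeland stability condition in the distinguished component. It follows that every spherical object is the image of a vector bundle under an autoequivalence, and that spherical twists fall into finitely many conjugacy classes. These results come from an inequality that bounds the minimal mass of an arbitrary object by the dimension of its self-extensions. The inequality also shows that all autoequivalences preserve the distinguished component. The stability theorem and the mass bound hold as well for twisted K3~surfaces and for Kuznetsov components of cubic and Gushel--Mukai fourfolds.
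\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a complex projective K3~surface. An object $S\in\Db(X)$ is \emph{spherical} if $\Hom^\bullet(S,S)\cong\bC\oplus\bC[-2]$. Line bundles and structure sheaves of smooth rational curves are spherical, and each spherical object $S$ defines an autoequivalence $T_S$ \cite{ST01}. Twisting one spherical object along others produces complexes with arbitrarily many cohomology sheaves. For instance, if $H$ is ample, then
$$
    T_{\cO_X}^{2n}(\cO_X(H)),\qquad n\in\bZ,
$$
are distinct spherical objects with the same Mukai vector. A basic problem about $\Db(X)$ is whether all spherical objects arise from sheaves by such operations.

Let $\Stab^\dag(X)$ be the distinguished component of the space of stability conditions \cite{Bri08}. Our main result is the following.

\begin{thm}\label{main:stable}
Let $X$ be a complex projective K3~surface. Then every spherical object of $\Db(X)$ is stable with respect to some $\sigma\in\Stab^\dag(X)$.
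\end{thm}

This reduces the classification of spherical objects to lattice theory. As in \cite{FL23}, the \emph{Torelli group} is the group of autoequivalences acting trivially on cohomology.

\begin{thm}\label{main:orbits}
Let $X$ be a complex projective K3~surface.
\begin{enumerate}
\item The Torelli group acts transitively on the spherical objects with a given Mukai vector.
\item Every spherical object is the image of a spherical vector bundle under an autoequivalence.
\item Spherical objects form finitely many orbits under $\Aut(\Db(X))$, so spherical twists form finitely many conjugacy classes. If $\NS(X)$ contains a hyperbolic plane and has odd discriminant, then every spherical object lies in the orbit of $\cO_X$.
\end{enumerate}
\end{thm}

In Picard number one, these statements follow from the work of Bayer--Bridgeland \cite{BB17}. Local analogues were proved by Ishii--Uehara \cite{IU05} for resolutions of $A_n$-singularities, and by Bapat--Deopurkar--Licata \cite{BDL21} and Hara--Wemyss \cite{HW22} for $2$-Calabi--Yau categories of type ADE. The procedure of \cite{BDL21} shrinks the range of phases of an object by spherical twists. It terminates in type ADE because the phases of stable objects are discrete, which is not the case on a K3~surface.

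\subsection{Realization problems and minimal mass}

Fan and Lai \cite{FL23} study autoequivalences of K3~surfaces by analogy with mapping classes. In Picard number one, they realize finite groups as symmetries of stability conditions, and they match spherical twists, modulo the Torelli group, with the holes of the period domain. Theorem~\ref{main:stable} is a realization statement of the second kind, valid in every Picard number and without passing to cohomology. It corresponds to the fact that every essential simple closed curve can be pinched.

As in Kerckhoff's solution of the Nielsen problem \cite{Ker83}, we proceed by minimizing a length. The \emph{mass} $m_\sigma(E)$ is the sum of $|Z(A)|$ over the Harder--Narasimhan factors $A$ of $E$. We call $\sigma$ \emph{normalized} if the real and imaginary parts of $Z$ are orthonormal for the Mukai pairing. Set
$$
    \mu(E)=\inf\{m_\sigma(E)\mid\sigma\in\Stab^\dag(X)\text{ normalized}\},
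    \qquad
    \hb(E,F)=\sum_k\dim\Hom(E,F[k]).
$$

\begin{thm}\label{main:mass}
Every object $E\in\Db(X)$ satisfies
$$
    \mu(E)^2\leq 2\max\{\hb(E,E)-4,\,0\}.
$$
\end{thm}

The constant $2$ is optimal on every K3~surface. One may compare the theorem with the fact that a curve with $k$ self-intersections has length $O(\sqrt{k})$ in a suitable hyperbolic metric \cite{AGPS17}. Theorems~\ref{main:stable} and \ref{main:mass} are deduced from a finer inequality, Theorem~\ref{thm:inequality}, and we prove all three for the K3~categories of Section~\ref{subsec:prelim}. The equality case of Theorem~\ref{thm:inequality} gives one half of Bridgeland's conjecture \cite[Conjecture~1.2]{Bri08}.

\begin{thm}\label{main:component}
Every autoequivalence of $\Db(X)$ preserves $\Stab^\dag(X)$.
\end{thm}

By \cite[Corollary~1.4]{Ouc26}, the whole space $\Stab(X)$ is therefore connected. We claim no priority for Theorem~\ref{main:component}, as Ouchi reports a proposed proof in a note added to \cite{Ouc26}. We do not address the other half of the conjecture, the simple connectedness of $\Stab^\dag(X)$, which has been announced by Fan--Lee--Li \cite{FLL26}.

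\subsection{Massless categories and framed objects}

At an interior minimum of the mass, Theorem~\ref{main:mass} follows by counting cancellations in a spectral sequence, in the spirit of Mukai's lemma \cite{Muk87}. The difficulty is that the minimum may occur on the boundary, where a subcategory $\sC$ of type ADE becomes massless. The count then acquires a local correction $\kappa(E,F)$ with no evident sign.

We show that $\kappa(E,F)$ depends only on the $\sC$-modules defined by $E$ and $F$, together with filtrations of their images in a $1$-Calabi--Yau quotient category. We call such data \emph{framed objects}. Minimality of the mass of $E$ gives $\kappa(E,F)\geq0$ for certain elementary framed objects $F$. The main point is that an indecomposable framed object whose framing is decomposable always has a self-extension that shrinks the framing by a definite proportion. This holds even when the framed object comes from a rigid object of $\Db(X)$, and it allows us to extend the inequality to all $F$.

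Degenerations with massless objects are studied in \cite{BPPW22}, and mass functions on the boundary of $\Stab^\dag(X)$ are studied in \cite{FLL26}. We prove the facts we need about them directly, and we do not use convexity of the mass. Projecting classes away from a finite root system is also the idea behind the harmonic heights of \cite{Ope26}.

\subsection*{Organization of the paper}

Section~\ref{sec:limits} constructs the limit points at which the mass attains its minimum. Section~\ref{sec:modules} treats modules over the massless category. In Section~\ref{sec:framed}, we define $\kappa$ and prove its positivity. The theorems above are proved in Section~\ref{sec:proofs}.

\section{Degenerations of stability conditions}\label{sec:limits}

In this section, we describe stability conditions near an intersection of root hyperplanes and compute the first variation of the mass there.

\subsection{Preliminaries on K3~categories}\label{subsec:prelim}

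By a \emph{K3~category} we mean a $\bC$-linear triangulated category $\sD$ with a dg enhancement such that:
\begin{itemize}
\item $\hb(E,F)$ is always finite, and $\RHom(E,F)\simeq\RHom(F,E)^*[-2]$ as dg bimodules;
\item the numerical Grothendieck group $\cN$, with the pairing $(\ ,\ )=-\chi$, is an even lattice of signature $(2,\rho)$;
\item a connected component $\Stab^\dag$ of the space of stability conditions covers $\cP_0^+$.
\end{itemize}
Here central charges are written as $Z=(\Omega,-)$ with $\Omega\in\cN_\bC$. The set $\cP^+$ is a component of the set of $\Omega$ whose real and imaginary parts span a positive plane. The subset $\cP_0^+\subseteq\cP^+$ is the complement of the hyperplanes $\delta^\perp$ for all \emph{roots}, that is, all $\delta\in\cN$ with $\delta^2=-2$. Examples are derived categories of K3~surfaces and twisted K3~surfaces, and Kuznetsov components of cubic and Gushel--Mukai fourfolds \cite{Bri08,HMS08,BLM21,PPZ22}; see \cite[Remark~1.2]{FLL26}.

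We write $v(E)\in\cN$ for the class of $E$ and $\phi^\pm(E)$ for its extreme phases. The following facts are standard \cite{Bri07,Bri08}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Stable objects satisfy $v^2\geq-2$, with equality exactly for the spherical ones. Distinct stable objects of the same phase satisfy $(v,v')\geq0$.
\item\label{S2} Stability of an object is an open condition, and semistability is closed. Along a path with $\Im Z$ constant, the heart $\sP(0,1]$ is constant.
\item\label{S3} Along a smooth path, $\phi^\pm(E)$ moves with speed at most $\sup_A|\Im(\dot Z(A)/Z(A))|$, where $A$ runs over stable objects. The derivative of $m(E)$ is $\sum_A|Z(A)|\Re(\dot Z(A)/Z(A))$, where $A$ runs over the stable factors of $E$.
\end{enumerate}
The mass is subadditive in exact triangles \cite[Proposition~3.3]{Ike21}.

\subsection{Limit points}

Fix $\Omega_0\in\cP^+$ whose real and imaginary parts are an orthonormal basis of a plane $\Pi$. Let $Z_0=(\Omega_0,-)$, and let $R$ be the finite set of roots in the negative-definite space $\Pi^\perp$. A nonzero class $v$ with $v^2\geq-2$ is called \emph{light} if $v\in R$, and \emph{heavy} otherwise. The form $\|v\|^2=2|Z_0(v)|^2-v^2$ is positive definite, so there is $c_0>0$ with $|Z_0(v)|\geq c_0\|v\|$ for all heavy $v$.

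Choose a small ball $B\subseteq\Pi^\perp_\bC$ around $0$. For $u\in B$, we then have $\Omega_0+u\in\cP^+$ and $|(\Omega_0+u,v)|\geq c_0\|v\|/2$ for heavy $v$, and light classes have smaller charges in absolute value than heavy ones. Let $B^\circ$ be the complement in $B$ of the hyperplanes $\delta^\perp$ for $\delta\in R$.

\begin{defn}
A \emph{limit point} $x$ over $\Omega_0$ is a connected component $U_x$ of the preimage of $\Omega_0+B^\circ$ in $\Stab^\dag$. For $\sigma\in U_x$ over $\Omega_0+u$, we denote by $\sigma_s$, $0<s\leq1$, the lift of $\Omega_0+su$ with $\sigma_1=\sigma$.
\end{defn}

If $R=\emptyset$, a limit point is just a stability condition with central charge $Z_0$.

\begin{lemma}\label{lem:limit}
Let $x$ be a limit point and $\sigma\in U_x$.
\begin{enumerate}
\item The objects whose $\sigma$-stable factors are all light form a thick subcategory $\sC\subseteq\sD$ that depends only on $x$.
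\item The objects with $\lim_{s\to0}\phi^\pm_{\sigma_s}=\phi$ define a slicing $\sP^0_\sigma(\phi)$ of $\sD$, which agrees with that of $\sigma$ on $\sC$. If $E$ has factors $A_j\in\sP_\sigma^0(\phi_j)$, then $Z_0(A_j)\in\bR_{\geq0}e^{i\pi\phi_j}$ vanishes exactly when $A_j\in\sC$, and
\begin{equation}\label{eq:expansion}
    m_{\sigma_s}(E)=\sum_j|Z_0(A_j)|+s\sum_j\Re\bigl(e^{-i\pi\phi_j}(u,v(A_j))\bigr)+O(s^2).
\end{equation}
\item The image of $\sP^0_\sigma$ is a slicing of $\sD/\sC$ that depends only on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that an object with light class is strictly $\sigma_s$-semistable. Its stable factors have smaller mass, so they are light. Light charges are merely rescaled as $s$ varies, so the object stays strictly semistable for nearby $s$. By \ref{S2}, the light stable objects are therefore the same for all $s$. Hence $\sC$ consists of the objects with $m_{\sigma_s}(E)\to0$, and it is thick. If $\sigma'$ is close to $\sigma$, then \ref{S3}, applied to the segments from $su$ to $su'$, shows that the phases and the logarithms of masses for $\sigma_s$ and $\sigma'_s$ are close, uniformly in $s$. Thus $\sC$ is locally constant on $U_x$.

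(2) A light class has $\dot Z/Z=1/s$, whereas a heavy class has $|\dot Z/Z|\leq C|u|$ with $C$ depending only on $\Omega_0$. By \ref{S3}, the functions $\phi^\pm_{\sigma_s}(E)$ are uniformly Lipschitz, and
\begin{equation}\label{eq:lsc}
    m_{\sigma_s}(E)\leq e^{C|u|}m_\sigma(E).
\end{equation}
So the number of heavy stable factors of $E$ is bounded. Light phases lie in a fixed discrete set, so the number of Harder--Narasimhan factors is bounded too. Along some sequence $s\to0$, their phases converge to finitely many values $\phi_j$. For small $s$ in this sequence, group the factors according to these limits. The Lipschitz bound prevents the gaps between the groups from closing as $s$ decreases. The grouped filtration is thus eventually constant, with factors $A_j\in\sP^0_\sigma(\phi_j)$. The $\sigma_s$-phases of $A_j$ are $\phi_j+O(s)$, so
$$
    m_{\sigma_s}(A_j)=\Re\bigl(e^{-i\pi\phi_j}Z_{\sigma_s}(A_j)\bigr)(1+O(s^2)).
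$$
The assertions follow.

(3) Let $A\in\sP^0_\sigma(\phi)$ and $A'\in\sP^0_\sigma(\psi)$ with $\phi>\psi$. Choose $t\in(\psi,\phi)$ such that $\bR e^{i\pi t}$ contains no nonzero value of $Z_0$. On the heart $\sP^0_\sigma(t,t+1]$, the function $\Im(e^{-i\pi t}Z_0)$ is nonnegative and vanishes exactly on $\sC$. So $\sC$ meets this heart in a Serre subcategory. If $E\to A$ has cone in $\sC$, the cohomology sequence then shows that the truncation $E_{\leq t}$ lies in $\sC$. Since $\Hom(E_{>t},A')=0$, every morphism $A\to A'$ in $\sD/\sC$ vanishes. Thus we get a slicing.

Now let $\sigma'$ be close to $\sigma$, so that the two limit slicings are close. Let $A^+\to A\to A^-$ be the $\sP^0_{\sigma'}$-truncation in which $A^+$ has phases $>\phi$. As an extension of $A$ by $A^-[-1]$, the object $A^+$ has $\sP^0_\sigma$-phases $\leq\phi$. All its phases in both slicings are close to $\phi$, so $\Im(e^{-i\pi\phi}Z_0(A^+))$ is both nonnegative and nonpositive. Hence $A^+\in\sC$. The part with phases $<\phi$ is treated in the same way, so the slicing of $\sD/\sC$ is locally constant on $U_x$.
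\end{proof}

In particular, $m_x(E)=\sum_j|Z_0(A_j)|$ depends only on $x$. Let $\fh\subseteq\Pi^\perp$ be the real span of $v(\sC)$, with the positive-definite form $\langle\ ,\ \rangle=\chi$. Let $\Sigma$ be the component of $\Stab(\sC)$ containing the restrictions of the $\sigma\in U_x$. From now on, a \emph{heart} of $\sC$ means $\sP_\tau(t,t+1]$ for some $\tau\in\Sigma$ and $t\in\bR$. We call $\tau$ \emph{generic} if non-proportional roots in $\fh$ have $\bR$-linearly independent charges.

\begin{lemma}\label{lem:directions}
Let $\tau\in\Sigma$.
\begin{enumerate}
\item Up to shift, there are finitely many $\tau$-stable objects. They are spherical, and there is at most one of each phase if $\tau$ is generic. Every heart has finite length, the classes of its simple objects form a basis of $\fh$, and all stability conditions with that heart lie in $\Sigma$.
\item Suppose that $u\in\Pi^\perp_\bC$ is orthogonal to no root in $R$ and that $(u,-)|_\fh=Z_\tau$. For small $s>0$, there is $\sigma\in U_x$ over $\Omega_0+su$ whose restriction to $\sC$ is $\tau$ rescaled by $s$.
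\end{enumerate}
\end{lemma}

\begin{proof}
The assertions on stable objects follow from \ref{S1} and the definiteness of $\fh$. A heart is generated by finitely many stable objects, so it has finite length. The classes of its simple objects lie in an open half-space and have pairwise nonpositive inner products, so they are independent. Stability conditions with this heart are given by the charges of the simple objects, and hence form a connected set.

For (2), join the restriction of a point of $U_x$ to $\tau$ by a path in $\Sigma$, and extend the central charges to a path in $\Pi^\perp_\bC$ ending at $u$. After a small perturbation fixing the endpoints, the path avoids the complex hyperplanes $\delta^\perp$. Rescale it into $B^\circ$ and lift it to $U_x$. By uniqueness of path lifting, the lift restricts to the rescaled path in $\Sigma$.
\end{proof}

\subsection{Minimizing the mass}

Normalizing $\sigma\in U_x$ by the action of $\widetilde{\mathrm{GL}}^+(2,\bR)$ multiplies masses by $1+O(|u|^2)$. Hence $m_x(M)\geq\mu(M)$ for every object $M$. We say that $x$ \emph{minimizes} $M$ if equality holds. In that case, the coefficient of $s$ in \eqref{eq:expansion} for $E=M$ is nonnegative for every $\sigma\in U_x$.

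\begin{lemma}\label{lem:minimizer}
If $M$ has two direct summands whose classes span a positive plane, then some limit point minimizes $M$.
\end{lemma}

\begin{proof}
Call the two classes $v_1,v_2$. The function $|Z(v_1)|+|Z(v_2)|$ is proper on the set of normalized central charges. So there is a minimizing sequence $\sigma_n$ whose charges converge to some $\Omega_0\in\cP^+$. After acting by elements of $\widetilde{\mathrm{GL}}^+(2,\bR)$ tending to the identity, we have $\sigma_n\in U_{x_n}$ for limit points $x_n$ over $\Omega_0$, with $u_n\to0$. By \eqref{eq:lsc}, $m_{x_n}(M)\to\mu(M)$. Each $m_{x_n}(M)$ is a sum of numbers $|Z_0(v)|$ with $v$ heavy, and such sums have no accumulation point. Hence $m_{x_n}(M)=\mu(M)$ for large $n$.
\end{proof}

\section{Modules over the massless category}\label{sec:modules}

Fix a limit point $x$ throughout this section and the next. Let $\sV$ be the derived category of dg $\sC$-modules whose values have finite-dimensional total cohomology. It contains $\sC$, and restriction gives a functor $\sD\to\sV$, $E\mapsto\RHom(-,E)|_\sC$, which we omit from the notation. For $G\in\sC$ and $V\in\sV$, the Calabi--Yau property gives a bimodule quasi-isomorphism
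\begin{equation}\label{eq:serre}
    \RHom_\sV(V,G)\simeq\RHom_\sV(G,V)^*[-2].
\end{equation}
In particular, restriction preserves morphisms from and to objects of $\sC$. Define $r(V)\in\fh$ by $\langle v(G),r(V)\rangle=\chi(G,V)$. For $E\in\sD$, we then have
$$
    v(E)=h(E)+r(E),\qquad h(E)\in\fh^\perp.
$$

\subsection{Truncation and phase reduction}

Let $\sA$ be a heart of $\sC$ with simple objects $S_a$. The \emph{degrees} of $V\in\sV$ with respect to $\sA$ are the integers $k$ such that $\Hom^k(S_a,V)\neq0$ for some $a$. The next lemma describes the weight structure of \cite{KN13} in our situation.

\begin{lemma}\label{lem:weights}
There are objects $P_a\in\sV$, called the \emph{cocores} of $\sA$, with $\Hom^\bullet(S_a,P_a)=\bC[-1]$ and $\Hom^\bullet(S_{a'},P_a)=0$ for $a'\neq a$. If $V$ and $V'$ have degrees in $[p,q]$ and $[p',q']$, then:
\begin{enumerate}
\item $\Hom^k(V,V')=0$ for $k>q'-p$;
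\item if $p=q=1$, then $V$ is a direct sum of cocores;
\item if $\Hom^p(S_a,V)\neq0$, there is a map $V\to P_a[1-p]$ that is surjective on $\Hom^\bullet(S_a,-)$, and if $\Hom^q(S_a,V)\neq0$, there is a map $P_a[1-q]\to V$ that is injective on $\Hom^\bullet(S_a,-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may regard $V$ as a minimal strictly unital $A_\infty$-module over a minimal model $\Gamma$ of the endomorphism algebra of $\bigoplus S_a$. The algebra $\Gamma$ is nonnegatively graded with $\Gamma^0=\prod_a\bC$, and the $P_a$ are its simple modules placed in degree one. Every operation with arguments in $\Gamma^{>0}$ strictly raises the degree in $V$, which proves (2) and (3). Part (1) follows from the reduced bar resolution, as $\Gamma^{>0}[1]$ is nonnegatively graded.
\end{proof}

\begin{lemma}\label{lem:truncation}
Let $(\sC^{\leq0},\sC^{\geq0})$ be the t-structure of a heart, $V\in\sV$, and $k\in\bZ$. There are exact triangles
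$$
    G\to V\to V'',\qquad V'\to V\to G'
$$
such that $G\in\sC^{\leq k}$ and $V''$ has degrees $>k$, while $G'\in\sC^{\geq k}$ and $V'$ has degrees $<k+2$.
\end{lemma}

\begin{proof}
Choose a generic $\tau$ with this heart. Let $S$ be the stable object of maximal phase $\alpha$ with $\Hom(S,V)\neq0$, and let $V_1$ be the cone of the evaluation map $W=\Hom(S,V)\otimes S\to V$. We claim that every map $S'\to V_1$ from a stable object of phase $\geq\alpha$ vanishes.

Pulling back gives a triangle $W\to Q\to S'$ and a map $Q\to V$ extending the evaluation. This map factors through the phase-$\alpha$ quotient of $Q$, which is a direct sum of copies of $S$. So it factors through the evaluation. The resulting map $Q\to W$ is a retraction, and hence $S'\to V_1$ lifts to $V$. The lift factors through $W$, which proves the claim.

Since phases are discrete, finitely many such steps produce the first triangle. The second is obtained dually, using \eqref{eq:serre}.
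\end{proof}

\begin{lemma}\label{lem:nogaps}
Let $P=\bigoplus P_a$. Suppose that $V\neq0$ has no nonzero summand in $\sC$ and has extreme degrees $p\leq q$. Then $\Hom^k(P,V)\neq0$ for all $k\leq q-1$, and $\Hom^k(V,P)\neq0$ for all $k\leq1-p$.
\end{lemma}

\begin{proof}
Suppose that $\Hom^k(P,V)=0$. Take $V'\to V\to G'$ with $G'\in\sC^{\geq k-1}$ and $V'$ of degrees $\leq k$. By Lemma~\ref{lem:weights}(1), $\Hom^k(P,G')=0$. The dimension of this space is the length of $H^{k-1}_\sA(G')$, so $G'\in\sC^{\geq k}$. Then $\Hom(G',V'[1])=0$, so $G'$ is a summand of $V$. Thus $G'=0$ and $q\leq k$. The second assertion is dual.
\end{proof}

The following is a version for modules of the phase reduction in \cite{BDL21}. For $V\neq0$, let $\alpha_\tau(V)$ and $\beta_\tau(V)$ be the largest and smallest phases of a $\tau$-stable object with a nonzero map to $V$.

\begin{lemma}\label{lem:reduction}
Let $\tau\in\Sigma$ be generic, $S$ be the stable object of phase $\alpha=\alpha_\tau(V)$, and $q\geq0$ be the largest degree of $V$ with respect to $\sP_\tau(\alpha-1,\alpha]$. If $\Hom^q(S,V)=0$, then $\tau'=T_S^{-1}\tau$ is a generic point of $\Sigma$ with
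$$
    \alpha_{\tau'}(V)<\alpha_\tau(V),\qquad\beta_{\tau'}(V)\geq\beta_\tau(V).
$$
\end{lemma}

\begin{proof}
We have $T_S^{-1}S=S[1]$. If $S'$ is stable with phase in $(\alpha+k,\alpha+k+1)$, then $T_S^{-1}S'$ is the fiber of the coevaluation map
\begin{equation}\label{eq:coev}
    S'\longrightarrow S[k+1]^{\oplus n_1}\oplus S[k+2]^{\oplus n_2}.
\end{equation}
For $k=0$, the first component is surjective in $\sP_\tau(\alpha,\alpha+1]$, where $S[1]$ is simple. Hence $T_S^{-1}$ maps the heart $\sP_\tau[\alpha,\alpha+1)$ into, and so onto, the heart $\sP_\tau(\alpha,\alpha+1]$. This gives $\tau'\in\Sigma$ and the first inequality.

The hypothesis implies that $\beta_\tau(V)<\alpha-q$ and that $\Hom(S[k],V)=0$ for $k\leq-q$. If $S'$ is stable of phase less than $\beta_\tau(V)$, then by \eqref{eq:coev} the object $T_S^{-1}S'$ lies in the extension closure of $S'$ and these $S[k]$. So it has no nonzero map to $V$.
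\end{proof}

Note that $S$ is simple in $\sP_\tau(\alpha-1,\alpha]$, and that the smallest degree of $V$ for this heart is $0$. Also, $\tau$ and $\tau'$ have the same discrete set of phases. The number of times the lemma can be applied in succession is therefore at most the number of phases in $[\beta_\tau(V),\alpha_\tau(V)]$.

\subsection{The quotient category}

Let $\sT=\sV/\sC$, enhanced as the Drinfeld quotient \cite{Dri04} by $\bigoplus S_a$. We write $\bfO(V,V')\subseteq\bfT(V,V')$ for the morphism complexes in $\sV$ and $\sT$. Their quotient is $\bfN(V,V')[1]$, where $\bfN(V,V')$ is the bar complex computing
$$
    \RHom(\textstyle\bigoplus S_a,V')\otimes^{\mathrm L}_\Gamma\RHom(V,\bigoplus S_a).
$$
Part (2) below is a chain-level form of Amiot's construction \cite{Ami09}.

\begin{prop}\label{prop:quotient}
\begin{enumerate}
\item The categories $\sV$ and $\sT$ are Hom-finite and Krull--Schmidt, and $\sT$ has finitely many indecomposable objects.
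\item There are chain maps $t\colon\bfT(V,V)\to\bC[-1]$ that vanish on $\bfO$ and satisfy $t(fg)=\pm t(gf)$ for $f\in\bfO$. The pairing $t(fg)$ induces quasi-isomorphisms
$$
    \bfN(V,V')\simeq\bfO(V',V)^*[-2],\qquad\bfT(V,V')\simeq\bfT(V',V)^*[-1].
$$
\end{enumerate}
\end{prop}

\begin{proof}
Given $U,V\in\sV$, use the second triangle of Lemma~\ref{lem:truncation} with $k\ll0$. By Lemma~\ref{lem:weights}(1), $\Hom(U,V)$ embeds in the finite-dimensional space $\Hom(U,G')$. As $\sV$ is idempotent complete, it is Krull--Schmidt.

By \eqref{eq:serre} and adjunction, $\bfN(V,V')\simeq\bfO(V',V)^*[-2]$ in the derived category of $\sV$-bimodules. The bar complex is a semifree bimodule, so this isomorphism is represented by a strict bimodule map. Evaluating at the identity defines $t$ on $\bfN[1]$, and hence on $\bfT$, with the stated symmetry. The second quasi-isomorphism follows from the five lemma, and $\sT$ is Hom-finite.

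Apply the two truncations of Lemma~\ref{lem:truncation} with $k=0$ in succession. They replace $V$ by an object that is isomorphic to it in $\sT$ and has no degree other than $1$. So every object of $\sT$ is a direct sum of copies of the $P_a$. Finally, $H^1\bfN(P_a,P_a)=\Hom^1(P_a,P_a)^*=0$. Thus $\End_\sT(P_a)$ is a quotient of the local algebra $\End_\sV(P_a)$.
\end{proof}

\section{Framed objects and their intersection numbers}\label{sec:framed}

We now isolate the contribution of $\sC$ to $\hb(E,F)$. Proposition~\ref{prop:comparison} relates this contribution to the first variation of the mass, and Theorem~\ref{thm:positivity} determines its sign.

\subsection{Filtered complexes}

All filtrations are decreasing, indexed by $\bR$, and have finitely many jumps. We consider filtered complexes $\bfK$ with each $H^k(\gr^s\bfK)$ finite-dimensional, and assign the \emph{weight} $k+s$ to this space. Such a complex is filtered quasi-isomorphic to a \emph{minimal model}. This is a direct sum of one-dimensional complexes and \emph{bars} $y\mapsto dy$, where the weight of $dy$ exceeds that of $y$ by more than $1$.

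For $c\in(0,1)$, let $\varepsilon_c(\theta)=1$ if $\theta\in(c,c+1]+2\bZ$, and $\varepsilon_c(\theta)=-1$ otherwise. We average over $c$ with the probability measure $d\nu=\frac\pi2\sin(\pi c)\,dc$, for which
\begin{equation}\label{eq:average}
    \int_0^1\varepsilon_c(\theta)\,d\nu=-\cos\pi\theta.
\end{equation}
Let $\partial_\bfK$ be the connecting homomorphism
$$
    \partial_\bfK\colon\ \mathsf A(\bfK)=\bigoplus_kH^k(\bfK/\bfK^{>c-k})\longrightarrow\mathsf B(\bfK)=\bigoplus_kH^{k+1}(\bfK^{>c-k}).
$$
If the weights of $\bfK$ are bounded, its \emph{excess} is
$$
    \ex_c(\bfK)=\dim H^\bullet(\bfK)-\sum_s\varepsilon_c(s)\,\chi(\gr^s\bfK).
$$

\begin{lemma}\label{lem:excess}
If the weights of $\bfK$ lie in $[0,2]$, then
$$
    \ex_c(\bfK)=2\bigl(\dim\mathsf A(\bfK)+\dim\mathsf B(\bfK)-\rk\partial_\bfK\bigr).
$$
If they lie in $(c,c+1]$, then $\ex_c(\bfK)=0$.
\end{lemma}

\begin{proof}
We check each summand of a minimal model. A one-dimensional summand of weight in $(c,c+1]$ contributes to neither side. Any other one has excess $2$ and contributes to exactly one of $\mathsf A$ and $\mathsf B$. A bar with weights $\theta\leq c$ and $\theta'>c+1$ has excess $2$ and contributes $1$ to each of $\dim\mathsf A$, $\dim\mathsf B$, $\rk\partial$. Every other bar has exactly one weight in $(c,c+1]$ and contributes to neither side.
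\end{proof}

\subsection{The local intersection number}

\begin{defn}
A \emph{framed object} $F$ is an object $V\in\sV$ together with a filtration of its image in $\sT$. Its \emph{phases} are the $\psi\in\bR$ for which $\gr^\psi F\in\sT$ is nonzero. Framed objects form the triangulated category $\sF=\sV\times_\sT\mathrm{Fil}(\sT)$, the homotopy fiber product of dg categories.
\end{defn}

By Proposition~\ref{prop:quotient}, $\sF$ is Hom-finite and idempotent complete, hence Krull--Schmidt. We write $(V,\psi)$ for $V$ with the filtration concentrated in phase $\psi$. We write $F\{1\}$ for $F[1]$ with all phases raised by $1$.

By the calculus of fractions, the filtration lifts to $\sV$. Thus $F$ has a \emph{presentation} as a twisted complex on objects $V_l\in\sV$ labelled by distinct numbers $\psi_l$, with twisting differential raising the label. Given presentations $(U_j,\phi_j)$ of $E$ and $(V_l,\psi_l)$ of $F$, we filter the complexes $\bfO$, $\bfT$, $\bfN$ of morphisms from $E$ to $F$ by placing the component from $U_j$ to $V_l$ at level $\psi_l-\phi_j$. The filtration on $\bfT$ is intrinsic, and
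\begin{equation}\label{eq:framedhom}
    \RHom_\sF(E,F)=\fib(\bfT^{\geq0}\to\bfT/\bfO).
\end{equation}

Choose a minimal model $\bfT\to\bfT_{\min}$, and let $\bfT_{>c}\subseteq\bfT_{\min}$ be the subcomplex spanned by the generators of weight $>c$. Define
$$
    \bfL_c=\fib(\bfO\to\bfT_{\min}/\bfT_{>c}),\qquad\ell_c(E,F)=\dim H^\bullet(\bfL_c).
$$
Explicitly, $\ell_c$ is the number of bars of $\bfT_{\min}$ with weights $\theta\leq c<\theta'$, plus the dimensions of the kernels and cokernels of the maps
$$
    H^k(\bfO)\longrightarrow\coker\bigl(H^k(\bfT^{>c-k})\to H^k(\bfT)\bigr).
$$
So it depends only on the framed objects. It is finite because $H^k(\bfO)=0$ for $k\gg0$ and $H^k(\bfN)=0$ for $k\ll0$. For the same reason, the sum in
$$
    b(U,V)=\langle r(U),r(V)\rangle-\sum_k(-1)^k\bigl(\dim\Hom^k_\sV(U,V)-\mathbf 1_{k\leq0}\dim\Hom_\sT^k(U,V)\bigr)
$$
is finite. Modifying $U$ or $V$ by an object of $\sC$ changes the inner product and the sum by the same Euler characteristic. Hence $b$ is a function on pairs of objects of $\sT$.

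\begin{defn}
For framed objects $E$ and $F$, set $\kappa(E,F)=\int_0^1\kappa_c(E,F)\,d\nu$, where
$$
    \kappa_c(E,F)=\ell_c(E,F)-\sum_{\phi,\psi}b\bigl(\gr^\phi E,\ \gr^\psi F[\lfloor c+\phi-\psi\rfloor]\bigr).
$$
\end{defn}

Both $\ell_c$ and $\kappa$ are additive on direct sums and invariant under $F\mapsto F\{1\}$. Let $s=\psi_l-\phi_j$ and $m=\lfloor c-s\rfloor$, so that $\varepsilon_c(s)=-(-1)^m$. The $(j,l)$-component of $\gr\bfL_c$ is the fiber of $\bfO(U_j,V_l)\to\bigoplus_{k\leq m}\Hom^k_\sT(U_j,V_l)[-k]$. Its Euler characteristic is $\langle r(U_j),r(V_l)\rangle+\varepsilon_c(s)\,b(U_j,V_l[m])$. Hence, for any presentations,
\begin{equation}\label{eq:kappa}
    \kappa_c(E,F)=\ex_c(\bfL_c)+\sum_{j,l}\varepsilon_c(\psi_l-\phi_j)\langle r(U_j),r(V_l)\rangle.
\end{equation}

\begin{lemma}\label{lem:subadditive}
For an exact triangle $F'\to F\to F''$ in $\sF$, we have $\kappa(E,F)\leq\kappa(E,F')+\kappa(E,F'')$, and likewise for $\ell_c$.
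\end{lemma}

\begin{proof}
Let $\bfT'$ and $\bfT''$ be the minimal models for $F'$ and $F''$. The connecting morphism is represented by a filtered chain map $f\colon\bfT''\to\bfT'[1]$, whose fiber $\widetilde\bfT$ is a model for $\bfT(E,F)$. The differential of $\widetilde\bfT$ raises weights by at least $1$, so we can form $\widetilde\bfL=\fib(\bfO\to\widetilde\bfT/\widetilde\bfT_{>c})$. This is an extension of $\bfL_c(E,F'')$ by $\bfL_c(E,F')$.

The complex $\widetilde\bfT$ is the direct sum of a minimal model and of contractible pieces $y\mapsto dy$ with weights $\theta,\theta+1$, which come from $\gr f$. The map from $\bfO$ is homotopic to one that avoids these pieces. Each piece with $\theta\in(c-1,c]$ thus adds one to $\dim H^\bullet(\widetilde\bfL)$, and the others add nothing. If there are $n$ pieces of the first kind, then
$$
    \ell_c(E,F)+n\leq\ell_c(E,F')+\ell_c(E,F'').
$$
Here $n$ is the sum over $\phi,\psi$ of the ranks of
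$$
    \Hom_\sT^m(\gr^\phi E,\gr^\psi F'')\longrightarrow\Hom_\sT^{m+1}(\gr^\phi E,\gr^\psi F'),\qquad m=\lfloor c+\phi-\psi\rfloor.
$$
Lift each triangle $\gr^\psi F'\to\gr^\psi F\to\gr^\psi F''$ to $\sV$. The long exact sequences, with the one in $\sT$ cut off after degree $m$, show that the $b$-term for $F$ is the sum of those for $F'$ and $F''$, minus $n$. The lemma follows.
\end{proof}

\subsection{Comparison with the ambient category}

By Lemma~\ref{lem:limit}(3), the Harder--Narasimhan filtration in $\sD/\sC$ turns each $E\in\sD$ into a framed object that depends only on $x$. Every $\sigma\in U_x$ gives a presentation of it by the factors $A_j\in\sP^0_\sigma(\phi_j)$. Let $A'_l\in\sP_\sigma^0(\psi_l)$ be the factors of a second object $F$. We denote by $e(E,F)$ the rank of the natural map
$$
    \Hom_\sD(E,F)\longrightarrow\bigoplus_{\phi_j=\psi_l}\Hom_{\sD/\sC}(A_j,A'_l).
$$

\begin{prop}\label{prop:comparison}
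\begin{enumerate}
\item Suppose that all objects of a heart $\sA\subseteq\sC$ are $\sigma$-semistable of phase $\psi$, and let $P$ be a cocore of $\sA$. Then
$$
    \kappa(E,(P,\psi))=-\sum_j\cos\pi(\psi-\phi_j)\,\langle r(A_j),r(P)\rangle.
$$
\item For all $E,F\in\sD$,
$$
    \hb(E,F)\geq\sum_{j,l}\cos\pi(\psi_l-\phi_j)\,(h(A_j),h(A'_l))+\kappa(E,F)+2e(E,F)+2e(F,E).
$$
\end{enumerate}
\end{prop}

\begin{proof}
We use the filtered triangles
\begin{equation}\label{eq:triangles}
    \bfN\to\bfL_c\to\bfT_{>c},\qquad\bfL_c\to\bfO\to\bfT_{\min}/\bfT_{>c}.
\end{equation}

(1) The degrees of $A_j$ with respect to $\sA$ lie in $[\psi-\phi_j,\psi-\phi_j+2]$. By Lemma~\ref{lem:weights}(1), both $\bfO(E,P)$ and $\bfO(P,E)$ have weights $\leq1$. So $\bfN(E,P)$ has weights $\geq1$. By \eqref{eq:triangles}, the weights of $\bfL_c$ lie in $(c,c+1]$, and its excess vanishes. Now average \eqref{eq:kappa} using \eqref{eq:average}.

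(2) The filtered complex $\bfK=\RHom_\sD(E,F)$ has weights in $[0,2]$ by Serre duality. With respect to the heart $\sC\cap\sP_\sigma(\phi_j-1,\phi_j]$, the degrees of $A_j$ are nonnegative, while those of $A'_l[k]$ are negative if $k+\psi_l-\phi_j>2$. So $\bfO$ has weights $\leq2$, and dually $\bfN$ has weights $\geq0$. By \eqref{eq:triangles}, $\bfL_c$ has weights in $[0,2]$, and
$$
    \mathsf A(\bfN)\cong\mathsf A(\bfL_c),\qquad\mathsf B(\bfL_c)\cong\mathsf B(\bfO).
$$

The map $\bfN\to\bfO$ also factors as $\bfN\to\bfK\to\bfO$, by composition in $\sD$ followed by restriction. The cone of the first map is $\overline\bfK=\RHom_{\sD/\sC}(E,F)$, which has weights $\geq0$ by Lemma~\ref{lem:limit}(3). Therefore $\mathsf A(\bfN)\to\mathsf A(\bfK)$ is injective. A morphism $E\to F$ defines a class in $\ker\partial_\bfK$. Its image in $H^0(\overline\bfK/\overline\bfK^{>0})$ is its associated graded map, which lies in the subspace $H^0(\gr^0\overline\bfK)$. Hence
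$$
    \rk\bigl(\ker\partial_\bfK\to\mathsf A(\bfK)/\mathsf A(\bfN)\bigr)\geq e(E,F).
$$
Serre duality transposes $\bfK(E,F)\to\bfO(E,F)$ into $\bfN(F,E)\to\bfK(F,E)$. For all but finitely many $c$, it exchanges $\mathsf B$ at $c$ with $\mathsf A$ at $1-c$. So $\mathsf B(\bfK)\to\mathsf B(\bfO)$ is surjective, and its kernel maps to $\coker\partial_\bfK$ with rank at least $e(F,E)$.

Thus $\partial_{\bfL_c}$ is obtained from $\partial_\bfK$ by restricting to a subspace and then passing to a quotient. The first operation lowers $\dim\mathsf A+\dim\mathsf B-\rk\partial$ by at least $e(E,F)$, and the second by at least $e(F,E)$. Lemma~\ref{lem:excess} gives
$$
    \hb(E,F)\geq\sum_{j,l}\varepsilon_c(\psi_l-\phi_j)\chi(A_j,A'_l)+\ex_c(\bfL_c)+2e(E,F)+2e(F,E).
$$
Substitute $\chi(A_j,A_l')=-(h(A_j),h(A'_l))+\langle r(A_j),r(A'_l)\rangle$, use \eqref{eq:kappa}, and average over $c$.
\end{proof}

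\subsection{Positivity}

Let $Q$ be the direct sum of all the indecomposable objects of $\sT$. For a framed object $F$, let $n(F)$ be the number of indecomposable summands of $\gr F=\bigoplus_\psi\gr^\psi F$. Define the \emph{size} of $F$ as $|F|=\dim\Hom_\sT(Q,\gr F)$. The size is subadditive in triangles and invariant under $\{1\}$. There is a constant $D\geq1$ with $n(F)\leq|F|\leq D\,n(F)$.

\begin{lemma}\label{lem:shrink}
If $F\in\sF$ is indecomposable and $n(F)\geq2$, then there is an exact triangle $F\to\widetilde F\to F$ in $\sF$ with $|\widetilde F|\leq2|F|-n(F)$.
\end{lemma}

\begin{proof}
Choose a presentation of $F$, and let $\bfO\subseteq\bfT$ be its endomorphism complexes. By the symmetry in Proposition~\ref{prop:quotient}(2), the trace $t$ vanishes on off-diagonal components. So the pairing $t(fg)$ gives a commutative square
$$
\begin{array}{ccc}
    \bfO&\longrightarrow&\bfT/\bfT^{>0}\\
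    \downarrow&&\downarrow\\
    (\bfT/\bfO)^*[-1]&\longrightarrow&(\bfT^{\geq0})^*[-1].
\end{array}
$$
Both vertical maps are quasi-isomorphisms, the right one because it is so on graded pieces. Let $\bfE=\RHom_\sF(F,F)$. By \eqref{eq:framedhom}, the cone of the top row is the cone of $\gr\colon\bfE\to\gr^0\bfT$, and the cone of the bottom row is $\bfE^*[-1]$. We obtain an exact sequence
\begin{equation}\label{eq:obstruction}
    \Hom^1_\sF(F,F)\longrightarrow\bigoplus_\psi\Hom^1_\sT(\gr^\psi F,\gr^\psi F)\longrightarrow\End_\sF(F)^*,
\end{equation}
whose second map sends $\eta$ to the functional $g\mapsto t(\eta\circ\gr g)$.

The algebra $\End_\sF(F)$ is the sum of the scalars and a nilpotent ideal $J$. Decompose each $\gr^\psi F$ into indecomposables so that $J$ acts by strictly triangular matrices modulo the radical of $\sT$. Call the summands $W_1,\dots,W_n$, where $n=n(F)$. By Proposition~\ref{prop:quotient}(2), there is $\eta_a\in\Hom^1_\sT(W_a,W_a)$ such that $g\mapsto t(\eta_ag)$ is the residue map $\End_\sT(W_a)\to\bC$.

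Since $n\geq2$, there are nonzero scalars $z_a$ with $\sum z_a=0$. The diagonal class $\eta=\sum z_a\eta_a$ pairs to zero with the identity and with $J$. By \eqref{eq:obstruction}, it comes from a self-extension $\widetilde F$ of $F$. The object $\gr\widetilde F$ is the direct sum of the self-extensions of the $W_a$ defined by the $z_a\eta_a$. Each connecting map $\Hom_\sT(Q,W_a)\to\Hom^1_\sT(Q,W_a)$ is nonzero, which gives the bound.
\end{proof}

\begin{thm}\label{thm:positivity}
Let $E$ be a framed object such that $\kappa(E,(P,\psi))\geq0$ for every cocore $P$ of every heart and every $\psi\in\bR$. Then $\kappa(E,F)\geq0$ for every framed object $F$.
\end{thm}

\begin{proof}
Suppose that there is a counterexample. We consider only framed objects whose phases are congruent modulo $\bZ$ to phases of this counterexample. This class is closed under summands, extensions, and $\{\pm1\}$. The function $b$ is biadditive and $\sT$ has finitely many indecomposables, so $\kappa(E,F)\geq-C|F|$ for a constant $C$. Let $\lambda>0$ be the smallest such constant on our class, and set
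$$
    g(F)=\kappa(E,F)+\lambda|F|\geq0.
$$

\emph{Step 1: $g$ vanishes on an indecomposable object with $n=1$.}
If $F$ is indecomposable and $n(F)\geq2$, then Lemmas~\ref{lem:subadditive} and \ref{lem:shrink} give $0\leq g(\widetilde F)\leq2g(F)-\lambda n(F)$. Hence
\begin{equation}\label{eq:gap}
    g(F)\geq\frac{\lambda}{2D}|F|.
\end{equation}
By the minimality of $\lambda$ and additivity, $g(F)/|F|$ takes arbitrarily small values on indecomposable objects of positive size. By \eqref{eq:gap}, it does so on those with $n(F)=1$. For these, $c\mapsto\ell_c(E,F)$ is a step function with nonnegative integer values and jumps in a fixed finite set, while the size and the $b$-term have finitely many possibilities. The values of $g$ on them thus have no accumulation point, and $0$ is attained.

We can therefore fix $\psi$ such that the following set is nonempty:
$$
    \sX=\{V\in\sV\text{ indecomposable}\mid n(V,\psi)=1,\ g(V,\psi)=0\}.
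$$

\emph{Step 2: extensions of objects of $\sX$ decompose.}
Let $V\in\sX$ and $f\in\Hom^m_\sV(V,V)$ with $m\geq1$. Then $f$ is the class of an exact triangle
$$
    (V,\psi)\{m-1\}\longrightarrow\widetilde F\longrightarrow(V,\psi)
$$
in $\sF$. Since $g(\widetilde F)\geq0$, the subadditivity inequalities for $\kappa$ and for the size are equalities. So $g(\widetilde F)=0$ and $|\widetilde F|=2|(V,\psi)|$. We have $n(\widetilde F)=2$: this is clear if $m>1$, and for $m=1$ the equality of sizes forces $f$ to vanish in $\sT$. Every summand of $\widetilde F$ has $g=0$, so \eqref{eq:gap} shows that
\begin{equation}\label{eq:split}
    \widetilde F\cong(V_1,\psi)\oplus(V_2,\psi)\{m-1\}\oplus G,\qquad V_1,V_2\in\sX,\quad G\in\sC.
\end{equation}

\emph{Step 3: bounding the degrees.}
Fix a generic $\tau\in\Sigma$, let $P$ be the sum of the cocores of its heart, and set $\ell(V)=\ell_{1/2}((P,\psi),(V,\psi))$. Let $\sX_1\subseteq\sX$ be the set on which the integer $\ell$ is minimal. If $V\in\sX_1$, then $V_1,V_2\in\sX_1$ in \eqref{eq:split} by Lemma~\ref{lem:subadditive}. The explicit description of $\ell_c$ gives
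\begin{align*}
    \ell(V)&\geq\sum_{k\geq1}\dim H^k\bfO(P,V)+\sum_{k\leq0}\dim H^k\bfN(P,V)\\
    &=\sum_{k\geq1}\dim\Hom^k(P,V)+\sum_{k\geq2}\dim\Hom^k(V,P).
\end{align*}
By Lemma~\ref{lem:nogaps}, the degrees of the objects of $\sX_1$ are uniformly bounded. So there is $K$ such that, starting from $\tau$ and any $V\in\sX_1$, Lemma~\ref{lem:reduction} can be applied at most $K$ times in succession.

\emph{Step 4: reduction to a cocore.}
Consider the stability conditions obtained from $\tau$ by at most $K$ successive inverse twists along stable objects. Up to shift, their stable objects form a finite set $\mathcal S$. Choose $V\in\sX_1$ minimizing $\sum_{S\in\mathcal S}\hb(S,V)$. By \eqref{eq:split} and minimality, every $f\in\Hom^m(V,V)$ with $m\geq1$ acts as zero on $\Hom^\bullet(S,V)$ for all $S\in\mathcal S$.

Apply Lemma~\ref{lem:reduction} to $V$ as long as possible. We reach a heart with a simple object $S\in\mathcal S$ such that $V$ has degrees in $[0,q]$, and both $\Hom^0(S,V)$ and $\Hom^q(S,V)$ are nonzero. Composing the two maps of Lemma~\ref{lem:weights}(3) gives an element of $\Hom^q(V,V)$ that acts nontrivially on $\Hom^\bullet(S,V)$. Hence $q=0$, and $V$ is a cocore of a shift of this heart. The hypothesis on $E$ now gives $g(V,\psi)\geq\lambda>0$, a contradiction.
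\end{proof}

\section{The realization problem for spherical objects}\label{sec:proofs}

We combine the preceding sections into an inequality at a minimum of the mass, and deduce the theorems of the introduction from it.

\subsection{The inequality at a minimum}

\begin{thm}\label{thm:inequality}
Let $\sD$ be a K3~category, and let $x$ be a limit point minimizing $M\in\sD$. Let $F\in\sD$ be arbitrary. Denote by $(\phi_j,m_j)$ and $(\psi_l,m'_l)$ the phases and masses of the factors of $M$ and $F$ at $x$. Then
\begin{equation}\label{eq:main}
    \hb(M,F)\geq\sum_{j,l}m_jm'_l\cos^2\pi(\psi_l-\phi_j)+2e(M,F)+2e(F,M).
\end{equation}
In particular,
\begin{equation}\label{eq:self}
    \tfrac12\,\mu(M)^2\leq\hb(M,M)-4e(M,M).
\end{equation}
\end{thm}

\begin{proof}
The vector $w=\sum_je^{-i\pi\phi_j}h(A_j)$, formed from the factors $A_j$ of $M$, depends only on $x$. Take a heart of $\sC$ with simple objects $S_a$ and cocores $P_a$, and take $\psi\in\bR$. For $y_a>0$, let $\tau\in\Sigma$ be the stability condition in which $S_a$ has phase $\psi$ and mass $y_a$. Then
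$$
    Z_\tau=-e^{i\pi\psi}\sum_ay_a\langle-,r(P_a)\rangle.
$$
Extend $Z_\tau$ to $u\in\Pi^\perp_\bC$ with an arbitrary component $u'\in(\Pi\oplus\fh)_\bC^\perp$. For generic $(y_a)$ and $u'$, Lemma~\ref{lem:directions} realizes a positive multiple of $u$ by a point of $U_x$. By Proposition~\ref{prop:comparison}(1), the nonnegativity of the linear term in \eqref{eq:expansion} reads
$$
    \Re(u',w)+\sum_ay_a\,\kappa(M,(P_a,\psi))\geq0.
$$
By continuity, this holds for all $u'$ and all $y_a\geq0$. Hence $w\in\Pi_\bC$, and $\kappa(M,(P_a,\psi))\geq0$ for all $a$. Theorem~\ref{thm:positivity} now gives $\kappa(M,F)\geq0$.

The sum in Proposition~\ref{prop:comparison}(2) equals $\sum_l\Re\bigl(e^{i\pi\psi_l}(w,h(A'_l))\bigr)$. As $w\in\Pi_\bC$, it is unchanged if all classes are projected to $\Pi$. The projections of $h(A_j)$ and $h(A'_l)$ have inner product $m_jm'_l\cos\pi(\psi_l-\phi_j)$, which proves \eqref{eq:main}. Finally, \eqref{eq:self} follows from
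\[
    2\sum_{j,l}m_jm_l\cos^2\pi(\phi_l-\phi_j)=\Bigl(\sum_jm_j\Bigr)^2+\Bigl|\sum_jm_je^{2\pi i\phi_j}\Bigr|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:mass}]
Let $G$ be a direct sum of two objects whose classes span a positive plane. By Lemma~\ref{lem:minimizer}, the object $M_N=E^{\oplus N}\oplus G$ is minimized by a limit point $x_N$. If $E$ lies in the massless category of some $x_N$, then $\mu(E)=0$. Otherwise, the matrix algebra acting on $E^{\oplus N}$ shows that $e(M_N,M_N)\geq N^2$ for all $N$. Since $\mu(M_N)\geq N\mu(E)$, dividing \eqref{eq:self} by $N^2$ and letting $N\to\infty$ gives
\begin{equation}\label{eq:massive}
    \tfrac12\,\mu(E)^2\leq\hb(E,E)-4.
\end{equation}
This completes the proof.
\end{proof}

\subsection{Classification of spherical objects}

\begin{proof}[Proof of Theorem~\ref{main:stable}]
If $E$ is spherical, then \eqref{eq:massive} is impossible. So $E$ lies in the massless category $\sC$ of some limit point $x$. Apply Lemma~\ref{lem:reduction} to $E$ as long as possible. We reach a generic $\tau\in\Sigma$ and a $\tau$-stable simple object $S$ of a heart $\sA$, such that $E$ has degrees in $[0,q]$ and both $\Hom^0(S,E)$ and $\Hom^q(S,E)$ are nonzero.

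By Serre duality, the extreme cohomology objects of $E$ are $H_\sA^0(E)$ and $H_\sA^{q-2}(E)$. The object $S$ is a subobject of the first and a quotient of the second. Thus the composition
$$
    E\longrightarrow S[2-q]\longrightarrow E[2-q]
$$
is nonzero on cohomology. As $E$ is spherical, $q=2$ and the composition is an isomorphism. Hence $E\cong S$. By Lemma~\ref{lem:directions}(2), $E$ is stable for some $\sigma\in U_x$.
\end{proof}

So far $\sD$ has been any K3~category. From now on, $\sD=\Db(X)$.

\begin{proof}[Proof of Theorem~\ref{main:orbits}]
(1) Let $S$ be spherical with class $\delta$. Choose $\sigma\in\Stab^\dag(X)$ for which it is stable, and write the central charge as $\Omega'+z\delta$ with $\Omega'\perp\delta$. After perturbing $\sigma$, we may assume that the segment $\Omega'+sz\delta$, $0\leq s\leq1$, meets no root hyperplane other than $\delta^\perp$. This segment lies in $\cP^+$, and $\Im(Z/z)$ is constant along it. By \ref{S2}, $S$ remains a simple object of a fixed heart, and hence stable, along its lift for $s>0$.

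The points of $\delta^\perp\cap\cP^+$ lying on no other root hyperplane form a path-connected set. Sufficiently near a compact path in this set, $\pm\delta$ are the only nonzero classes with $v^2\geq-2$ and $|Z(v)|\leq|Z(\delta)|$. So $S$ cannot become strictly semistable there. It follows that two spherical objects $S,S'$ of class $\delta$ are stable for some $\sigma,\sigma'\in\Stab^\dag(X)$ with the same central charge. By \cite[Theorems~1.1 and 13.3]{Bri08}, we have $\sigma'=\Phi(\sigma)$ for some $\Phi$ in the Torelli group. By \ref{S1}, $\Phi(S)$ is an even shift of $S'$.

(2) Using a line bundle, the twist $T_{\cO_X}$, and a shift, we can make the rank of $S$ positive. Every root of positive rank is the class of a spherical vector bundle \cite{Kul90}, so the claim follows from (1).

(3) The orientation-preserving isometries of $\cN$ that act trivially on its discriminant group extend to Hodge isometries of the Mukai lattice. They are therefore induced by autoequivalences; see \cite[Corollary~3]{HMS09}. They form a subgroup of finite index in $\mathrm O(\cN)$, which has finitely many orbits on roots. Under the additional hypothesis, $\cN$ contains two orthogonal hyperbolic planes and every root has divisibility one. Eichler's criterion \cite[Proposition~3.3]{GHS09} then gives a single orbit.
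\end{proof}

\subsection{The equality case and the distinguished component}

Fix a very ample class $H$ with $H^2=2g-2>2$, and set $d=\sqrt{H^2}$. Let $I$ be the ideal sheaf of $g$ distinct points, and let $L$ be a line bundle without cohomology on a smooth curve in $|H|$. The classes
$$
    v(I)=(1,0,1-g),\qquad v(L)=(0,H,0)
$$
are the real and imaginary parts of $e^{iH}$. They are orthogonal of square $d^2$, and no root is orthogonal to both. For a normalized central charge with plane $\Pi$, a class of square $d^2$ satisfies $|Z(v)|\geq d$, with equality only if $v\in\Pi$. Hence
\begin{equation}\label{eq:lower}
    \mu(\Phi(I\oplus L))\geq2d\qquad\text{for every }\Phi\in\Aut(\Db(X)).
\end{equation}
If the points avoid the curve, then $\RHom(I,L)=0$, so $\hb(I\oplus L,I\oplus L)=2d^2+8$. Letting $d\to\infty$ shows that the constant in Theorem~\ref{main:mass} is optimal.

\begin{proof}[Proof of Theorem~\ref{main:component}]
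Let $\Phi$ be an autoequivalence. Choose $I$ and $L$ with the points off the curve, and let $x$ minimize $M=\Phi(I\oplus L)$. Neither summand is massless, so $e(M,M)\geq2$. Then \eqref{eq:self} shows that \eqref{eq:lower} is an equality. So $x$ lies over the plane spanned by $v(\Phi I)$ and $v(\Phi L)$. This plane is orthogonal to no root, so $x$ is a stability condition $\sigma\in\Stab^\dag(X)$, and
$$
    m_\sigma(\Phi I)=m_\sigma(\Phi L)=d.
$$
The charges of the factors of $\Phi I$ therefore lie on one ray, and those of $\Phi L$ lie on a perpendicular ray. Thus $\sum_jm_j\cos^2\pi(\psi-\phi_j)=d$ for every $\psi$, and \eqref{eq:main} gives
\begin{equation}\label{eq:calibration}
    d\cdot m_\sigma(\Phi F)\leq\hb(I\oplus L,F)\qquad\text{for all }F\in\Db(X).
\end{equation}

Given $y\in X$, choose a second pair $I',L'$ whose points and curve avoid $y$ and are in general position with respect to the first pair. The right-hand side of \eqref{eq:calibration} equals $d^2$ for $F=I'$ and for $F=L'$. By \eqref{eq:lower}, $\sigma$ also minimizes $\Phi(I'\oplus L')$. So \eqref{eq:calibration} holds for the second pair as well, and taking $F=\cO_y$ gives $d\cdot m_\sigma(\Phi\cO_y)\leq1$.

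Let $\sigma'$ be $\Phi^{-1}(\sigma)$, rescaled by $d$ and rotated so that its central charge is $e^{\pm iH}$. This charge takes values in $\bZ[i]$, so every stable object has mass at least $1$. Hence every $\cO_y$ is $\sigma'$-stable, of odd phase. The Harder--Narasimhan factors of $I$ have even phases, so its filtration splits by Serre duality. As $I$ is indecomposable, it is semistable of some even phase $\phi$. Since $\Hom(I,\cO_y)\neq0$, the phase of $\cO_y$ lies in $[\phi,\phi+2]$, and thus equals $\phi+1$ for all $y$.

All skyscraper sheaves are therefore $\sigma'$-stable of the same phase, and the central charge of $\sigma'$ spans a positive plane orthogonal to no root. By \cite[Sections~10 and 11]{Bri08}, $\sigma'\in\Stab^\dag(X)$. Hence $\Phi$ preserves this component.
\end{proof}

\end{document}
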